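\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\cO{{\mathcal O}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\cV{{\mathcal V}}
\def\Sch{{\mathbf S}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Syzygies of Veronese threefolds]
{On the Ein--Lazarsfeld conjecture for syzygies of Veronese threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Mathematics Subject Classification (2020): 13D02, 14F17, 14N05}

\begin{document}

\begin{abstract}
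Ein and Lazarsfeld conjectured the exact range of $p$ in which the
Koszul group $K_{p,q}(\P^n,\cO(b);\cO(d))$ is nonzero. We study the
first open dimension $n=3$. For all $b\geq 0$ and $d\geq b+3$ we prove
that the row $q=2$ begins within $(b+2)^2/16$ of the predicted place,
an error which does not depend on $d$ (Theorem \ref{thm:main}). We
prove the conjecture itself, in every degree, for the row $q=2$ when
$b\leq 2$ and for the row $q=1$ when $b\geq d-6$. We also prove it for
all rows and all twists when $d\leq 7$. The full conjecture for $\P^3$
is not settled here.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $S$ be the homogeneous coordinate ring of $\P^n$ and let $d\geq 1$
and $b$ be integers. The subject of this paper is the shape of the
minimal free resolution of the Veronese module $\bigoplus_q S_{b+qd}$
over $\Sym S_d$. Its terms are described by Koszul cohomology.

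\begin{definition}
We write $K_{p,q}(n,b;d)$ for the cohomology of the Koszul complex
\begin{equation*}
\wedge^{p+1}S_d\otimes S_{b+(q-1)d}\rightarrow
\wedge^{p}S_d\otimes S_{b+qd}\rightarrow
\wedge^{p-1}S_d\otimes S_{b+(q+1)d}.
\end{equation*}
When $n=3$ we abbreviate it to $K_{p,q}(b;d)$.
\end{definition}

\noindent The basic vanishing theorems for these groups go back to Green.

\begin{theorem}[M. Green, \cite{G1}, \cite{G2}]\label{thm:Green}
Let $0\leq b<d$.\\
$(1)$ $K_{p,0}(n,b;d)=0$ for $p\geq \dim S_b$.\\
$(2)$ If $q\geq 1$, then $K_{p,q}(n,b;d)=0$ for $p\leq (q-1)d+b$.
\end{theorem}

\noindent In the other direction, G. Ottaviani and R. Paoletti \cite{OP}
showed that $K_{3d-2,2}(n,0;d)\neq 0$ for $n\geq 2$ and $d\geq 3$. This
was later extended to all rows and twists.

\begin{theorem}[L. Ein, D. Erman and R. Lazarsfeld, \cite{EL},
\cite{EEL}]\label{thm:EEL}
Let $b\geq 0$, $0\leq q\leq n$ and $d\geq b+q+1$. Then
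$K_{p,q}(n,b;d)\neq 0$ whenever
\begin{equation*}
\textstyle
\binom{d+q}{q}-\binom{d-b-1}{q}-q\ \leq\ p\ \leq\
\binom{d+n}{n}-\binom{d+n-q}{n-q}+\binom{n+b}{n-q}-q-1 .
\end{equation*}
\end{theorem}

\noindent {\bf Conjecture} (\cite[Conjecture 7.5]{EL}). In the situation
of Theorem \ref{thm:EEL}, $K_{p,q}(n,b;d)=0$ for all other $p$.\\

For $n\leq 2$ the conjecture follows from Theorem \ref{thm:Green} and
duality. To see what it says for $n=3$, put
\begin{equation*}
r_d=\binom{d+3}{3}\quad\mbox{and}\quad
h(d,t)=\binom{d+2}{2}-\binom{d-t+2}{2}=td-\frac{t(t-3)}{2}
\end{equation*}
for $1\leq t\leq d$. Thus $h(d,t)$ is the value at $d$ of the Hilbert
function of a plane curve of degree $t$. As we recall in $\S 2.1$, the
conjecture for $\P^3$ amounts to the following two statements.
\begin{enumerate}
\item[(A)] If $d\geq b+3$, then $K_{p,2}(b;d)=0$ for $p<h(d,b+3)-2$.
\item[(B)] If $d\geq b+2$, then $K_{p,1}(b;d)=0$ for $p>r_d-2-h(d,d-b-1)$.
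\end{enumerate}

\noindent {\bf Remark 1.1.} Statement (A) predicts vanishing up to about
$(b+3)d$, while Theorem \ref{thm:Green} reaches $d+b$. For $b=0$ it is
the case $n=3$ of the conjecture of \cite{OP} that $(\P^n,\cO(d))$
satisfies property $N_{3d-3}$. W. Bruns, A. Conca and T. R\"omer
\cite{BCR} proved property $N_{d+1}$, and T. Vu proved the conjecture of
\cite{OP} for $d=3,4$ and all $n$ (see \cite{Vu}). J. Park \cite{JP}
showed that the lower bound in Theorem \ref{thm:EEL} has the right order
of growth in $d$, but not with the conjectured leading coefficient.
\qed\\

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $b\geq 0$.\\
$(1)$ For every $d\geq b+3$,
\begin{equation*}
K_{p,2}(b;d)=0\quad\mbox{for}\quad p<h(d,b+3)-2-\frac{(b+2)^2}{16}.
\end{equation*}
$(2)$ Statement {\rm (A)} holds if $b\leq 2$, and statement {\rm (B)}
holds if $b\geq d-6$.\\
$(3)$ The Ein--Lazarsfeld conjecture holds for $n=3$ and $d\leq 7$.
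\end{theorem}

This falls short of the whole conjecture for $\P^3$. Up to duality, the
first group which it leaves undecided is $K_{36,2}(3;8)$. However, we
show in $\S 4.1$ that for each $b$ statement (A) reduces to the finitely
many degrees $d\leq 2b+4$.

Theorem \ref{thm:main} comes from a statement which compares consecutive
Veronese embeddings. Let $M_d$ be the kernel of the evaluation map
$S_d\otimes\cO_{\P^3}\rightarrow\cO_{\P^3}(d)$.

\begin{theorem}\label{thm:step}
Let $d>t\geq 2$ and $t\leq k<h(d,t)$. Assume that
\begin{enumerate}
\item[$(\alpha)$] $H^2(\P^3,\wedge^jM_{d-1}(t-3))=0$ for all $j\leq k-t$,
and
\item[$(\beta)$] either $4k<d(d+t+1)+5t$, or $(d,t,k)$ is $(7,5,29)$ or
$(7,6,32)$.
\end{enumerate}
Then $H^2(\P^3,\wedge^kM_d(t-3))=0$.
\end{theorem}

To prove it we fix a plane $H=\{x=0\}$ and filter $\wedge^kM_d$ by the
number of factors which lie outside $xM_{d-1}$. The part with at most
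$t$ such factors is treated by an elementary transformation along $H$.
Each remaining piece is controlled by a first cohomology group on $H$.
These groups need not vanish. We show instead that their weights are
incompatible with the action of $\GL_4$. This requires a bound on the
third row of the Schur modules occurring in them (Proposition
\ref{prop:rows}).

Elementary transformations along a hyperplane belong to Hirschowitz's
m\'ethode d'Horace \cite{Hi}. The filtration of $M_d$ by the forms
divisible by a varying linear form is used in a different way in
\cite{JP}, for an induction on $n$. Bounds on the number of rows of Schur
modules also play a central role in \cite{Vu}, where they are obtained
by other means.\\

{\bf Organization of the paper.} Section 2 collects the facts on kernel
bundles and representations that we use. Section 3 contains the proofs
of Theorems \ref{thm:step} and \ref{thm:main}. Section 4 gives some
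consequences, including one for arbitrary threefolds.\\

{\bf Notations.} We work over $\C$. All representations are rational and
finite dimensional. The space $\P(U)$ parametrizes rank one quotients of
$U$. For $\nu=(\nu_1\geq\nu_2\geq\cdots)$ we denote by $\Sch_\nu$ the
Schur functor and we put $|\nu|=\sum\nu_i$.

\section{Preliminaries}
From now on $\dim U=4$, $S=\Sym U$ and $\P^3=\P(U)$. Cohomology is taken
on $\P^3$ unless another space is indicated.

\subsection{Kernel bundles}
The bundle $M_d$ has rank $r_d-1$ and determinant $\cO(-d)$. The exact
sequences
\begin{equation}\label{eq:wedge}
0\rightarrow\wedge^{k}M_d\rightarrow\wedge^kS_d\otimes\cO\rightarrow
\wedge^{k-1}M_d(d)\rightarrow 0
\end{equation}
and Serre duality give
\begin{equation}\label{eq:dict}
\begin{aligned}
K_{p,2}(b;d)&\cong H^2(\wedge^{p+2}M_d(b)),\\
K_{p,1}(b;d)&\cong H^1(\wedge^{p+1}M_d(b))\cong
H^2(\wedge^{r_d-2-p}M_d(d-b-4))^* .
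\end{aligned}
\end{equation}
For $1\leq t\leq d$ consider the statement
\begin{equation*}
V(d,t):\qquad H^2(\wedge^kM_d(t-3))=0\quad\mbox{for all }k<h(d,t).
\end{equation*}
By \eqref{eq:dict}, (A) is $V(d,b+3)$ and (B) is $V(d,d-b-1)$.

The rest of the conjecture for $\P^3$ is known. Theorem \ref{thm:Green}
gives the row $q=0$ and the beginning of the row $q=1$. The duality
$K_{p,q}(b;d)^*\cong K_{r_d-4-p,3-q}(d-4-b;d)$ of \cite{G1} turns these
into the row $q=3$ and the end of the row $q=2$.

On every projective space the kernel bundle of $\cO(d)$ is $1$-regular,
and regularity is subadditive for tensor products of vector bundles
\cite[Proposition 1.8.9]{La}. Exterior powers are direct summands of
tensor powers. Hence if $E$ is a direct summand of a tensor product of
$s$ kernel bundles on a projective space, then
\begin{equation}\label{eq:reg}
H^1(E(c))=0\quad\mbox{for }s\leq c+1 .
\end{equation}

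\subsection{Some vanishing lemmas}

\begin{lemma}\label{lem:tensor}
Let $\cE$ be a vector bundle on $\P^3$ with $H^2(\cE)=H^3(\cE(-1))=0$,
and let $\cF$ be a $0$-regular coherent sheaf. Then
$H^2(\cE\otimes\cF)=H^3(\cE\otimes\cF(-1))=0$.
\end{lemma}

\begin{proof}
There is an exact sequence
$\cO(-1)^{\oplus u}\rightarrow\cO^{\oplus v}\rightarrow\cF\rightarrow 0$
by \cite[Proposition 1.8.8]{La}. Tensor it with $\cE$ and use the right
exactness of $H^3$.
\end{proof}

\begin{lemma}\label{lem:top}
If $1\leq t<d$ and $j<h(d,t)$, then $H^3(\wedge^jM_{d-1}(t-4))=0$.
\end{lemma}

\begin{proof}
The dual of this group is $K_{r_{d-1}-1-j,0}(d-1-t;d-1)$. By Theorem
\ref{thm:Green}.$(1)$ it is zero if $j<r_{d-1}-r_{d-1-t}$. Finally
\begin{equation*}
r_{d-1}-r_{d-1-t}=\sum_{m=d-t}^{d-1}\binom{m+2}{2}\geq
\sum_{m=d-t}^{d-1}(m+2)=h(d,t).\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lem:base}
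Statements $V(d,1)$ and $V(d,d)$ hold for every $d$. Moreover
$H^2(\wedge^kM_d(t-3))=0$ whenever $k<t$.
\end{lemma}

\begin{proof}
The last assertion holds because $\wedge^kM_d$ is $k$-regular. For
$1\leq k\leq d$ we have
$H^2(\wedge^kM_d(-2))\cong H^1(\wedge^{k-1}M_d(d-2))=0$ by
\eqref{eq:wedge} and \eqref{eq:reg}. This is $V(d,1)$. Next,
\begin{equation*}
H^2(\wedge^kM_d(d-3))^*\cong H^1(\wedge^{r_d-1-k}M_d(-1))\cong
K_{r_d-2-k,0}(d-1;d).
\end{equation*}
If $k<h(d,d)=\binom{d+2}{2}-1$, then $r_d-2-k\geq r_{d-1}$, and Theorem
\ref{thm:Green}.$(1)$ gives $V(d,d)$.
\end{proof}

\subsection{Null modules}
Fix $0\neq x\in U$ and put $U'=U/\C x$. Let $G=\GL(U)$ and let
$P\subset G$ be the stabilizer of the line $\C x$. For a $P$-module or a
$P$-equivariant sheaf $A$ we write
$A\langle w\rangle=A\otimes(\C x)^{\otimes w}$. We call a $P$-module
\textit{null} if every $P$-linear map from it to a $G$-module is zero.

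\begin{lemma}\label{lem:null}
$(1)$ Quotients and extensions of null modules are null. The tensor
product of a null module and a $G$-module is null. A null $G$-module is
zero.\\
$(2)$ If $w<\nu_1$, then $\Sch_\nu U'\langle w\rangle$ is null.
\end{lemma}

\begin{proof}
Part $(1)$ is immediate from the definition. For $(2)$, let $B\subset P$
be the Borel subgroup of a complete flag in $U$ which starts with $\C x$.
The $P$-module $\Sch_\nu U'\langle w\rangle$ is irreducible and contains
a $B$-eigenvector of weight $(w,\nu_1,\nu_2,\nu_3)$. A $B$-eigenvector in
a $G$-module has dominant weight. So a nonzero map to a $G$-module forces
$w\geq\nu_1$.
\end{proof}

\section{The main theorem}
We keep the notations of $\S 2.3$ and add the following.
\begin{enumerate}
\item[$\bullet$] $H=\P(U')\subset\P^3$ : the plane $x=0$, with coordinate
ring $S'=\Sym U'$
\item[$\bullet$] $M'_d$ : the kernel of $S'_d\otimes\cO_H\rightarrow\cO_H(d)$
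\item[$\bullet$] $\cV$ : the kernel of
$S'_d\otimes\cO_{\P^3}\rightarrow\cO_H(d)$, a vector bundle on $\P^3$
\item[$\bullet$] $\cI$ : the kernel of the surjection
$M_d\rightarrow M'_d$, a vector bundle on $\P^3$
\end{enumerate}
Multiplication by $x$ and the snake lemma give exact sequences
\begin{gather}
0\rightarrow M_{d-1}\langle 1\rangle\rightarrow M_d\rightarrow\cV
\rightarrow 0,\label{eq:MV}\\
0\rightarrow M_{d-1}\rightarrow\cI\rightarrow S'_d\otimes\cO(-1)
\rightarrow 0,\label{eq:MI}\\
0\rightarrow S_{d-1}\langle 1\rangle\otimes\cO_H\rightarrow M_d|_H
\rightarrow M'_d\rightarrow 0.\label{eq:MH}
\end{gather}
Locally $S'_d\otimes\cO$ has a basis $e_0,e_1,\ldots$ such that
$xe_0,e_1,e_2,\ldots$ is a basis of $\cV$. Hence there are exact sequences
\begin{gather}
0\rightarrow\wedge^i\cV\rightarrow\wedge^iS'_d\otimes\cO\rightarrow
\wedge^{i-1}M'_d(d)\rightarrow 0,\label{eq:up}\\
0\rightarrow\wedge^iS'_d\otimes\cO(-1)\rightarrow\wedge^i\cV\rightarrow
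\wedge^{i}M'_d\rightarrow 0.\label{eq:down}
\end{gather}
The sequences \eqref{eq:MV}, \eqref{eq:MH} and \eqref{eq:up} are
$P$-equivariant as written. The other two are used only for vanishing
statements. A complement to $\C x$ in $U$ splits \eqref{eq:MH},
though not equivariantly.\\

\noindent {\bf Proof of Theorem \ref{thm:step}.} Put $\cE=\wedge^kM_d$.
The sequence \eqref{eq:MV} defines a $P$-stable filtration
$0=F_{-1}\subset F_0\subset\cdots\subset F_k=\cE$, where $F_i$ is the
image of $\wedge^{k-i}M_{d-1}\otimes\wedge^iM_d$. Its quotients are
\begin{equation*}
\cG_i=F_i/F_{i-1}=\wedge^{k-i}M_{d-1}\otimes\wedge^i\cV\langle k-i\rangle .
\end{equation*}
Let $I_i$ be the image of $H^2(F_i(t-3))$ in $H^2(\cE(t-3))$.\\

\underline{\textit{Step 1.}} We show that $I_t=0$. Consider
$\cL=(\wedge^k\cI)(tH)$ and $\cE+\cL$ as subsheaves of $\cE(tH)$.

Near a point of $H$ choose a basis $\{u_\sigma\}\cup\{v_\tau\}$ of $M_d$
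such that the $v_\tau$ restrict to a basis of the subbundle in
\eqref{eq:MH}. Then $\{xu_\sigma\}\cup\{v_\tau\}$ is a basis of $\cI$. So
$\cL$ has a basis consisting of the elements $x^{i-t}\,u\wedge v$, where
$u$ is a product of $i$ of the $u_\sigma$ and $v$ is a product of $k-i$
of the $v_\tau$. Filter $(\cE+\cL)/\cE$ by the order $j$ of the pole along
$H$. The $j$-th quotient is the subbundle of $\cE|_H(j)$ spanned by the
$u\wedge v$ with $i\leq t-j$. Therefore $(\cE+\cL)/\cE$ is a successive
extension of the sheaves
\begin{equation*}
\wedge^iM'_d(j)\otimes\wedge^{k-i}S_{d-1},\qquad j\geq 1,\quad i+j\leq t.
\end{equation*}
For these indices $i\leq t-1\leq (t-3+j)+1$. By \eqref{eq:reg} the sheaf
$((\cE+\cL)/\cE)(t-3)$ has no first cohomology, and so
\begin{equation}\label{eq:inj}
H^2(\cE(t-3))\rightarrow H^2((\cE+\cL)(t-3))\quad\mbox{is injective.}
\end{equation}

Let $\cL'\subset\cL$ be the image of
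$(\wedge^{k-t}M_{d-1}\otimes\wedge^t\cI)(tH)$. Since
$M_d\subset\cI(H)$, we have $F_t\subset\cL'$. By \eqref{eq:MI}, $\cL'$ is
a successive extension of the bundles
\begin{equation*}
\wedge^{k-t+j}M_{d-1}(j)\otimes\wedge^{t-j}S'_d,\qquad 0\leq j\leq t.
\end{equation*}
By $(\alpha)$ and Lemma \ref{lem:top}, Lemma \ref{lem:tensor} applies to
$\wedge^{k-t}M_{d-1}(t-3)$ and the $0$-regular bundle
$M_{d-1}^{\otimes j}(j)$. It gives
$H^2(\wedge^{k-t+j}M_{d-1}(t-3+j))=0$. Hence $H^2(\cL'(t-3))=0$. The
inclusion $F_t\subset\cE+\cL$ factors through $\cL'$, so $I_t=0$ by
\eqref{eq:inj}.\\

\underline{\textit{Step 2.}} We reduce the theorem to an inequality
between weights. By \eqref{eq:down} and Lemma \ref{lem:top} we have
$H^3(\cG_i(t-3))=0$ for all $i$, and hence $H^3(F_i(t-3))=0$ for all $i$.
Thus $H^2(\cG_i(t-3))$ is the cokernel of
$H^2(F_{i-1}(t-3))\rightarrow H^2(F_i(t-3))$, and it surjects onto
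$I_i/I_{i-1}$. Since $I_k=H^2(\cE(t-3))$ is a $G$-module, Step 1 and
Lemma \ref{lem:null} show that it suffices to prove that
$H^2(\cG_i(t-3))$ is null for every $i\geq t+1$.

Fix such an $i$ and put $c=d+t-3$. By \eqref{eq:up} and $(\alpha)$, the
$P$-module $H^2(\cG_i(t-3))$ is a quotient of
\begin{equation*}
H^1\big(H,\wedge^{i-1}M'_d\otimes\wedge^{k-i}M_{d-1}|_H\,(c)\big)
\langle k-i\rangle .
\end{equation*}
Now use \eqref{eq:MH} with $d-1$ in place of $d$. That sequence splits,
so all connecting maps vanish. Hence the last module has a $P$-stable
filtration with quotients
\begin{equation*}
T_a\otimes\wedge^{k-i-a}S_{d-2}\,\langle 2(k-i)-a\rangle,
\qquad 0\leq a\leq k-i,
\end{equation*}
where
\begin{equation*}
T_a=H^1\big(H,\wedge^{i-1}M'_d\otimes\wedge^aM'_{d-1}(c)\big).
\end{equation*}
The group $P$ acts on $T_a$ through $\GL(U')$. By Lemma \ref{lem:null} it
remains to prove that
\begin{equation}\label{eq:goal}
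\nu_1>w:=2(k-i)-a\qquad\mbox{whenever }\Sch_\nu U'\subset T_a .
\end{equation}

\underline{\textit{Step 3.}} We prove \eqref{eq:goal}. Put $s=i-1+a$.
Since $T_a\neq 0$, \eqref{eq:reg} gives $s\geq c+2$. The action of the
scalars gives $|\nu|=sd-a+c$.\\

\underline{\textit{Case 1.}} Assume that $s\geq 2c+1$. We use
$3\nu_1\geq|\nu|$, $i\geq t+1$ and $k\leq h(d,t)-1$ to get
\begin{align*}
3(\nu_1-w)&\geq s(d+2)+c+2+4i-6k\\
&\geq(2c+1)(d+2)+c+4t+6-6(h(d,t)-1)\\
&=2(d-t)^2+t^2-1>0 .
\end{align*}

\underline{\textit{Case 2.}} Assume that $c+2\leq s\leq 2c$. Proposition
\ref{prop:rows} below gives $\nu_3\leq(s-c-2)d$. Hence
$2\nu_1\geq\nu_1+\nu_2\geq(c+2)d+c-a$, and
\begin{equation}\label{eq:case2}
\begin{aligned}
2(\nu_1-w)&\geq(c+2)d+c+(s+1)+3i-4k\\
&\geq(c+2)d+2c+3t+6-4k\\
&=d(d+t+1)+5t-4k .
\end{aligned}
\end{equation}
This proves \eqref{eq:goal} under the first alternative of $(\beta)$.

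For the two exceptional triples the last line of \eqref{eq:case2} is
zero. If \eqref{eq:goal} fails, then all the inequalities above are
equalities. So $s=c+2$, $i=t+1$, $a=d-1=6$ and $\nu_1=\nu_2$. We use
Proposition \ref{prop:rows}.$(2)$ and the notations introduced before it.
It embeds $T_a$ in
\begin{equation*}
H^1\big(Y,\wedge^t\Sym^6Q\otimes\wedge^6\Sym^5Q\otimes L_1^{c+2}(c)\big).
\end{equation*}
The variety $Y$ is the bundle $\P(Q)$ over the dual plane $H^\vee$, and
$L_1^{c+2}(c)=(\det Q)^{c+2}(-2)$. So this group is
$H^0(H^\vee,\wedge^t\Sym^6Q\otimes(\det Q)^{c+16})$. By the Borel--Weil
theorem, a summand with $\nu_1=\nu_2$ corresponds to an
$\mathrm{SL}_2$-invariant in $\wedge^t\Sym^6\C^2$. There is none, since
\begin{equation*}
\wedge^5\Sym^6\C^2\cong\Sym^{10}\C^2\oplus\Sym^6\C^2\oplus\Sym^2\C^2,
\qquad\wedge^6\Sym^6\C^2\cong\Sym^6\C^2 .
\end{equation*}
This completes the proof. \qed\\

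We turn to the bound used in Case 2. Put $R=M'_1=\Omega_H(1)$ and let
$\pi:Y=\P(R)\rightarrow H$ be the flag variety of $U'$. On $Y$ there are
tautological sequences
\begin{equation*}
0\rightarrow L_2\rightarrow\pi^*R\rightarrow L_1\rightarrow 0
\quad\mbox{and}\quad
0\rightarrow L_1\rightarrow Q\rightarrow\cO(1)\rightarrow 0,
\end{equation*}
where $Q=(U'\otimes\cO_Y)/L_2$. The relative cotangent bundle is
$\Omega_\pi=L_2\otimes L_1^{-1}$. By Bott's theorem \cite{Bo}, a nonzero
cohomology group of $L_1^u\otimes L_2^v(e)$ is the module $\Sch_\nu U'$
for which $(\nu_1+2,\nu_2+1,\nu_3)$ is a permutation of $(e+2,u+1,v)$. In
particular $\nu_3\leq v$. The same theorem shows that $\Sch_\mu R(c)$ has
no higher cohomology on $H$ if $\mu_1\leq c+1$.

\begin{proposition}\label{prop:rows}
Let $E=M'_{d_1}\otimes\cdots\otimes M'_{d_s}$ with $1\leq d_m\leq d$ for
all $m$. Assume that $s=c+2+j$ with $0\leq j\leq c-2$.\\
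$(1)$ If $\Sch_\nu U'\subset H^1(H,E(c))$, then $\nu_3\leq jd$.\\
$(2)$ If $j=0$, then the map
\begin{equation*}
H^1(H,E(c))\rightarrow
H^1\Big(Y,\bigotimes_{m=1}^s(L_1\otimes\Sym^{d_m-1}Q)(c)\Big)
\end{equation*}
induced by the natural surjections
$\pi^*M'_e\rightarrow L_1\otimes\Sym^{e-1}Q$ is injective.
\end{proposition}

\begin{proof}
We use a truncated relative de Rham complex. The cancellation in Step 3
is the one behind the dual BGG complex of Faltings \cite{Fa}.\\

\underline{\textit{Step 1.}} For a vector bundle $W$ on $H$, let
$\nabla:\pi^*W\rightarrow\pi^*W\otimes\Omega_\pi$ be differentiation along
the fibers. By a \textit{filtered bundle} we mean such a $W$ together
with a finite filtration $\pi^*W=F^0\supset F^1\supset\cdots$ by
subbundles satisfying $\nabla F^p\subset F^{p-1}\otimes\Omega_\pi$. Tensor
products of filtered bundles are filtered by the Leibniz rule. To a
filtered bundle we attach the complex
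\begin{equation*}
\cD(W)=\big[\,\pi^*W/F^{j+1}\stackrel{\nabla}{\longrightarrow}
(\pi^*W/F^j)\otimes\Omega_\pi\,\big]
\end{equation*}
in degrees $0$ and $1$. There is a natural map
$\pi^{-1}W\rightarrow\cD(W)$. The mapping cone of the induced map on
\v{C}ech complexes defines groups $\Phi^q(W)$ and a long exact sequence
\begin{equation*}
\cdots\rightarrow\Phi^q(W)\rightarrow H^q(H,W)\rightarrow
{\mathbb H}^q(Y,\cD(W))\rightarrow\Phi^{q+1}(W)\rightarrow\cdots .
\end{equation*}
Since $\dim Y=3$, we have $\Phi^q(W)=0$ for $q\geq 6$.\\

\underline{\textit{Step 2.}} Filter $R$ by $F^1=L_2$ and $M'_e$ by
$F^1=L_2\otimes S'_{e-1}$, with $F^2=0$ in both cases. Give $\det R$,
$\cO(c)$ and trivial bundles the filtration with $F^1=0$. Then
$\gr^0M'_e=L_1\otimes\Sym^{e-1}Q$. The Koszul resolution of the ideal of
a point gives an exact sequence of filtered bundles
\begin{equation*}
0\rightarrow\det R\otimes S'_{e-2}\rightarrow R\otimes S'_{e-1}
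\rightarrow M'_e\rightarrow 0 .
\end{equation*}
It stays exact on graded pieces. Indeed, on $\gr^1$ it is an isomorphism,
and on $\gr^0$ it is the tensor product of $L_1$ with
\begin{equation*}
0\rightarrow L_2\otimes S'_{e-2}\rightarrow S'_{e-1}\otimes\cO_Y
\rightarrow\Sym^{e-1}Q\rightarrow 0 .
\end{equation*}
Tensoring these resolutions we obtain a resolution
$C_\bullet\rightarrow E(c)$ which is exact on graded pieces. As a filtered
bundle, $C_i$ is a direct sum of copies of
$(\det R)^i\otimes R^{\otimes(s-i)}(c)$. Then $\cD(C_\bullet)$ resolves
$\cD(E(c))$. Consequently $\Phi^1(E(c))=0$ provided that
\begin{equation}\label{eq:Phi}
\Phi^{1+i}(C_i)=0\quad\mbox{for }0\leq i\leq 4 .
\end{equation}

\underline{\textit{Step 3.}} We prove \eqref{eq:Phi}. Put $m=s-i$. Then
$m\geq c+j-2\geq 2j$. The filtration of $R^{\otimes m}$ is stable under
permutations of the factors. So, as a filtered bundle, $C_i$ is a direct
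sum of copies of
\begin{equation*}
W_l=\Sym^{m-2l}R\otimes(\det R)^{i+l}(c)=\Sch_{(s-l,\,i+l)}R(c),
\qquad 0\leq 2l\leq m .
\end{equation*}
Here $\gr^pW_l=L_1^{m-p}\otimes L_2^p\otimes(\det R)^i(c)$ for
$l\leq p\leq m-l$, and the other graded pieces are zero.

If $l>j$, then $\cD(W_l)=0$. Also $s-l\leq c+1$, so $W_l$ has no higher
cohomology. Hence $\Phi^{1+i}(W_l)=H^{1+i}(H,W_l)=0$.

If $l\leq j$, then $j\leq m-l$. For $l<p\leq m-l$, the map
$\gr^pW_l\rightarrow\gr^{p-1}W_l\otimes\Omega_\pi$ induced by $\nabla$ is
$p-l$ times the canonical isomorphism. Therefore the subcomplex
\begin{equation*}
\big[F^{l+1}/F^{j+1}\rightarrow(F^l/F^j)\otimes\Omega_\pi\big]
\subset\cD(W_l)
\end{equation*}
is acyclic, and $\cD(W_l)\rightarrow\gr^lW_l$ is a quasi-isomorphism. We
have $\gr^lW_l=L_1^{m-2l}\otimes(\det R)^{i+l}(c)$, and the natural map
$W_l\rightarrow\mathbf{R}\pi_*\gr^lW_l$ is an isomorphism. So
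$\Phi^q(W_l)=0$ for all $q$. This proves \eqref{eq:Phi}.\\

\underline{\textit{Step 4.}} We have shown that the
$\GL(U')$-equivariant map
\begin{equation*}
H^1(H,E(c))\rightarrow{\mathbb H}^1(Y,\cD(E(c)))
\end{equation*}
is injective. For $j=0$ this is $(2)$. In general it follows that every
irreducible summand of $H^1(H,E(c))$ occurs in the cohomology of
$\pi^*E(c)/F^{j+1}$ or of $(\pi^*E(c)/F^j)\otimes\Omega_\pi$. Filter these
two bundles by homogeneous line bundles $L_1^u\otimes L_2^v(e)$. A factor
$\gr^0M'_{d_m}$ contributes $0$ to $v$, a factor $\gr^1M'_{d_m}$
contributes at most $d$, and $\Omega_\pi$ contributes $1$. So $v\leq jd$
for the first bundle and $v\leq(j-1)d+1\leq jd$ for the second. Bott's
theorem gives $\nu_3\leq jd$.
\end{proof}

\noindent {\bf Proof of Theorem \ref{thm:main}.} We have
$h(d,t)=h(d-1,t)+t$. Also, with $e=d-t$,
\begin{equation}\label{eq:defect}
d(d+t+1)+5t=4h(d,t)-e(t-1-e).
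\end{equation}
$(1)$ Fix $t\geq 2$. We claim that for all $d\geq t$,
\begin{equation}\label{eq:uniform}
H^2(\wedge^kM_d(t-3))=0\quad\mbox{for }k<h(d,t)-\frac{(t-1)^2}{16}.
\end{equation}
By Lemma \ref{lem:base} we may assume that $d>t$ and $k\geq t$. Condition
$(\alpha)$ holds by induction on $d$. Condition $(\beta)$ holds by
\eqref{eq:defect}, since $e(t-1-e)\leq(t-1)^2/4$. So Theorem
\ref{thm:step} proves the claim. Now take $t=b+3$ and $k=p+2$ in
\eqref{eq:dict}.\\
$(2)$ By Theorem \ref{thm:step}, Lemma \ref{lem:base} and
\eqref{eq:defect}, for $d>t\geq 2$ we have
\begin{equation}\label{eq:exact}
V(d-1,t)\Longrightarrow V(d,t)\qquad\mbox{if }e(t-1-e)\leq 3 .
\end{equation}
The implication also holds for $(d,t)=(7,5)$ and $(7,6)$. In these cases
$e(t-1-e)=4$, so the inequality in $(\beta)$ fails only for
$k=h(d,t)-1$, which gives the two exceptional triples.

If $t\leq 5$, then $e(t-1-e)\leq 3$ unless $(d,t)=(7,5)$. Starting from
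$V(t,t)$ and $V(d,1)$, we obtain $V(d,t)$ for all $t\leq 5$ and
$d\geq t$. This is (A) for $b+3\leq 5$ and (B) for $d-b-1\leq 5$.\\
$(3)$ It remains to prove $V(6,6)$, $V(7,7)$ and $V(7,6)$. The first two
are in Lemma \ref{lem:base}, and we have just seen that $V(6,6)$ implies
$V(7,6)$. \qed

\section{Applications and examples}

\subsection{Reduction to finitely many degrees}

\begin{corollary}\label{cor:finite}
Fix $b\geq 0$. If {\rm (A)} holds for $d=2b+4$, then it holds for all
$d\geq 2b+4$.
\end{corollary}

\begin{proof}
Put $t=b+3$. If $d\geq 2b+5$, then $e=d-t\geq t-1$, so
\eqref{eq:exact} applies.
\end{proof}

\subsection{Complete rows}
Theorems \ref{thm:EEL} and \ref{thm:main} determine several rows of the
Betti table in every degree.\\

\noindent {\bf Example 4.2.1.} For $d\geq 4$ and $d\geq 5$ respectively,
\begin{align*}
K_{p,2}(1;d)\neq 0&\iff 4d-4\leq p\leq r_d-d,\\
K_{p,2}(2;d)\neq 0&\iff 5d-7\leq p\leq r_d-d+1 .
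\end{align*}
Similarly, for $d\geq 6$ we have $K_{p,1}(d-6;d)\neq 0$ if and only if
$d-5\leq p\leq r_d-5d+3$. \qed

\subsection{Arbitrary threefolds}
Castelnuovo--Mumford regularity allows one to transfer vanishing theorems
from Veronese embeddings of projective space to other varieties, as in
E. Park's paper \cite{EP}. In our situation this gives the following.

\begin{corollary}\label{cor:threefold}
Let $X$ be a projective variety of dimension at most three and let $A$
be an ample and base point free line bundle on $X$. Let $b\geq 0$ and
$d\geq b+3$, and let $\cF$ be a coherent sheaf such that
$H^i(X,\cF\otimes A^{-b-i})=0$ for all $i\geq 1$. Then
\begin{equation*}
K_{p,2}(X,\cF;A^d)=0\quad\mbox{for}\quad
p<h(d,b+3)-2-\frac{(b+2)^2}{16}.
\end{equation*}
If $b\leq 2$ or $d\leq 7$, the last term can be omitted.
\end{corollary}

\begin{proof}
Four sections of $A$ without common zero define a finite map
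$f:X\rightarrow\P^3$, and $(f_*\cF)(-b)$ is $0$-regular. Let $j\leq p+2$.
Then $H^2(\wedge^jM_d(b))=0$ by the proof of Theorem \ref{thm:main}, and
$H^3(\wedge^jM_d(b-1))=0$ by Lemma \ref{lem:top} with $d+1$ in place of
$d$. So Lemma \ref{lem:tensor} gives
$H^2(X,f^*\wedge^jM_d\otimes\cF)=0$.

Let $V$ be the image of $S_d$ in $H^0(X,A^d)$, and let $M_V\subset M$ be
the kernel bundles of $V$ and of $H^0(X,A^d)$. Then $M_V$ is a direct
summand of $f^*M_d$ and $M/M_V$ is trivial. It follows that
$H^2(X,\wedge^{p+2}M\otimes\cF)=0$. Since $H^1(X,\cF)=0$, the analogue of
\eqref{eq:wedge} on $X$ gives inclusions
\begin{equation*}
K_{p,2}(X,\cF;A^d)\subset H^1(X,\wedge^{p+1}M\otimes\cF\otimes A^d)
\subset H^2(X,\wedge^{p+2}M\otimes\cF)=0 .\qedhere
\end{equation*}
\end{proof}

\noindent {\bf Example 4.3.1.} Let $X$ be a smooth threefold. By Kodaira
vanishing, Corollary \ref{cor:threefold} applies to
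$\cF=\omega_X\otimes A^{b+4}$. For instance,
$K_{p,2}(X,\omega_X\otimes A^5;A^d)=0$ for $d\geq 4$ and $p\leq 4d-5$.
Example 4.2.1 shows that this bound is optimal for every such $d$. \qed

\end{document}
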